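\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\UNil}{\mathrm{UNil}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\x}{\times}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Smooth realization of UNil in dimension four]{Smooth realization of UNil in dimension four\\ and surgery with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
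Call a closed oriented 4-manifold isotropic if its equivariant intersection form on $\pi_2$ is zero. Using embedded surfaces and reflection groups, we prove that smooth surgery and Wall realization hold in dimension four, for every fundamental group, after connected sum with an isotropic manifold. Unlike $S^2\x S^2$, such a summand does not erase Cappell's $\UNil$. In particular, for one fixed $A$, infinitely many closed smooth 4-manifolds are simple homotopy equivalent to $\RP^4\cs\RP^4\cs A$, no two of them are topologically $h$-cobordant, and none is a connected sum of three non-simply connected manifolds. We also obtain infinite orientable families, and a smoothing theorem for topological 4-manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The main theorem says that smooth surgery works in dimension four, for every fundamental group, once we add a connected summand that contributes nothing to the intersection form on $\pi_2$. A closed oriented 4-manifold $A$ is \textbf{isotropic} if its equivariant intersection form $\pi_2(A)\x\pi_2(A)\to\Z[\pi_1A]$ is identically zero. For a matrix $\alpha$ over an integral group ring, let $\|\alpha\|$ be the sum of the absolute values of all coefficients of all its entries.

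\begin{thm}\label{Thm_Main}
There are smooth isotropic 4-manifolds $A_{k,g}$, for $k,g\geq1$, such that the following hold for every finitely presented group $\pi$ and orientation character $w$.
\begin{enumerate}
\item Let $f:M\to X$ be a degree one normal map from a closed smooth 4-manifold to a simple Poincar\'e complex with fundamental group $\pi$. Suppose its obstruction in $L_4^s(\Z[\pi],w)$ vanishes. Then, for some $A=A_{k,g}$, the map
\[
f\cs\id_A: M\cs A\longrightarrow X\cs A
\]
is smoothly normally bordant to a simple homotopy equivalence.
\item Let $X$ be a closed smooth 4-manifold with fundamental group $\pi$. Let $\theta\in L_5^s(\Z[\pi],w)$ be represented by a $2k\x2k$ matrix $\alpha$, and let $A=A_{k,g}$ with $g\geq\|\alpha\|^2$. Then the image of $\theta$ is the obstruction of a smooth normal bordism from the identity of $X\cs A$ to a simple homotopy equivalence
\[
M_\theta\longrightarrow X\cs A.
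\]
The manifold $M_\theta$ is stably diffeomorphic to $X\cs A$.
\end{enumerate}
\end{thm}

In Part (2), the summand does not depend on which group elements occur in $\alpha$. So one summand serves for infinitely many elements of Cappell's group $\UNil$.

\begin{cor}\label{Cor_UNil}
There are a smooth isotropic 4-manifold $A$ and closed smooth 4-manifolds $M_1,M_2,\ldots$ such that:
\begin{enumerate}
\item each $M_j$ is simple homotopy equivalent and stably diffeomorphic to the manifold $\RP^4\cs\RP^4\cs A$;
\item no two of the $M_j$ are homeomorphic, or even topologically $h$-cobordant;
\item no $M_j$ is topologically $h$-cobordant to a connected sum of three non-simply connected manifolds.
\end{enumerate}
\end{cor}

The same method applies to the multisignature and gives orientable examples.

\begin{cor}\label{Cor_Orientable}
Let $L\neq S^3$ be a 3-dimensional lens space. For some smooth isotropic $A$, infinitely many closed smooth orientable 4-manifolds are simple homotopy equivalent and stably diffeomorphic to $(S^1\x L)\cs A$, and no two of them are topologically $h$-cobordant.
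\end{cor}

Theorem \ref{Thm_Main} has two classical predecessors.

\begin{rem}
Freedman's surgery theorem \cite{Freedman,FQ} needs no summand, but it is topological and requires a good fundamental group. Smoothly some summand is necessary, since Donaldson's theorem \cite{Donaldson} forbids removing the hyperbolic planes from a $K3$ surface. Cappell--Shaneson \cite{CS} proved the analogue of Theorem \ref{Thm_Main} with copies of $S^2\x S^2$ in place of $A$. However, a manifold obtained by Wall realization becomes standard after adding enough copies of $S^2\x S^2$. An isotropic summand, by contrast, can be cancelled (Theorem \ref{Thm_Cancel}).
\end{rem}

\subsection{Background}

Cappell's groups $\UNil$ are summands of the surgery groups of an amalgamated product. They obstruct the splitting of a homotopy equivalence along a hypersurface \cite{CappellUnitary,CappellSplit}. He used them to show that, in high dimensions, being a connected sum is not a homotopy invariant \cite{CappellSums}. The group $D_\infty=\Z/2*\Z/2$ was treated by Connolly--Ranicki, Connolly--Davis, and Banagl--Ranicki \cite{CR,CD,BR}. We need the following case.

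\begin{thm}[{\cite{CappellUnitary,CD}}]\label{Thm_CD}
Let $w$ be nontrivial on both factors of $D_\infty$. Then $L_5(\Z[D_\infty],w)$ has the direct summand
\[
\UNil_5(\Z;\Z^-,\Z^-)\cong\UNil_3(\Z;\Z,\Z),
\]
which is an infinite group of exponent four.
\end{thm}

Jahren--Kwasik \cite{JK} and Brookman--Davis--Khan \cite{BDK} combined this with Freedman's theorem to obtain infinitely many topological manifolds homotopy equivalent to $\RP^4\cs\RP^4$ that are not nontrivial connected sums. Kwasik--Schultz \cite{KS} found infinitely many topological manifolds simple homotopy equivalent to $S^1\x L$. These constructions do not provide smooth structures. We do not decide whether those manifolds are themselves smoothable.

Kasprowski--Powell--Ray \cite[\S1]{KPR} asked for an infinite collection of closed smooth orientable 4-manifolds that are homotopy equivalent but pairwise non-homeomorphic. Corollary \ref{Cor_Orientable} supplies one within a single simple homotopy type. Among recent smooth examples, Kasprowski--Nicholson \cite{KN} give homotopy equivalent pairs that are not simple homotopy equivalent, and Hofmann--Nicholson \cite{HN} give infinitely many homotopy types in one stable diffeomorphism class.

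Kreck--L\"uck--Teichner \cite{KLT} found a smooth 4-manifold for which a free splitting of $\pi_1$ is not realized by a connected sum up to homotopy. They found another for which it is realized topologically but not smoothly. Corollary \ref{Cor_UNil} gives the intermediate case: the splitting exists up to simple homotopy but not topologically.

\subsection{Categories and decorations}

Manifolds and $h$-cobordisms are topological unless they are called smooth, and 4-manifolds are connected. We write $Z\sim Z'$ if $Z$ and $Z'$ are $h$-cobordant, $Z^\circ$ for the complement of an open ball, and $nZ$ for an $n$-fold connected sum.

We identify $\pi_2(M)$ with $H_2(\wt M)$. So a based closed oriented surface in $M$ has a class in $\pi_2(M)$, provided its fundamental group maps trivially. Immersions are generic, and $\lambda,\mu$ are Wall's intersection and self-intersection numbers \cite[\S5]{Wall}. An immersed sphere is \textbf{framed} if its normal bundle is trivial. An immersed disc bounded by a framed knot is \textbf{framed} if that framing extends over its normal bundle.

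Elements of $L_5^s$ are represented by simple automorphisms of the hyperbolic quadratic form with basis $e_1,f_1,\ldots,e_k,f_k$ \cite[\S6]{Wall}. The map $L^s_*\to L^h_*$ is a rational isomorphism. It is an isomorphism for $D_\infty$, whose Whitehead group is zero.

\subsection{Tools}\label{Subsec_Tools}

The proofs rest on the following known results.
\begin{enumerate}
\item Davis's reflection group trick \cite{Davis}, recalled in the proof of Proposition \ref{Prop_Reflection}. It was used in \cite{DHHRS} to pass from compact exotic 4-manifolds to closed aspherical ones.
\item The Norman trick \cite{Norman}, recalled in Lemma \ref{Lem_Norman}, and boundary twisting \cite[\S1.3]{FQ}. A boundary twist of a disc attached to a surface changes its framing by $\pm1$ and creates one intersection with that surface.
\item Wall's constructions \cite[\S\S5--6]{Wall}, which are valid in dimension four once the spheres are embedded with geometric duals (see \cite{CS} and \cite[\S11.3]{FQ}). Say that a list of classes in $\pi_2$ is \textbf{standardly embedded} if it is represented by the spheres $S^2\x\pt$ of a smooth connected summand $m(S^2\x S^2)$.
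\begin{enumerate}
\item Suppose a preferred basis of a lagrangian in the kernel of a 2-connected normal map is standardly embedded. Then surgery on it yields a simple homotopy equivalence.
\item Let $\beta$ be a simple automorphism of the hyperbolic summand of $X\cs m(S^2\x S^2)$. Suppose the classes $\beta(e_i)$ are standardly embedded. Then $m$ trivial surgeries on $X$, followed by surgery on these classes, give a normal bordism with obstruction $[\beta]\in L_5^s$.
\end{enumerate}
\item Freedman's theorems \cite{Freedman,FQ}. An isometry between the forms of closed simply connected 4-manifolds is induced by a homeomorphism if the forms are even or the Kirby--Siebenmann invariants $\ks$ agree. A closed manifold homotopy equivalent to $S^1\x S^3$ is homeomorphic to it. Topological Wall realization holds for virtually cyclic fundamental groups. Topological transversality holds in all dimensions.
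\end{enumerate}

\subsection{Motivation}

The Farrell--Jones conjecture assembles the surgery groups of any group from those of its virtually cyclic subgroups. The terms not accounted for by finite subgroups are $\UNil$-groups. With this in view, Khan \cite{Khan} reduced the groups $\UNil_*(\Z[F];\Z[F],\Z[F])$ to a normal abelian Sylow 2-subgroup of $F$, and deduced the existence of infinitely many nonsplittable homotopy equivalences in high dimensions. The geometric purpose of such computations is to count the manifolds in a homotopy type, and the passage from algebra to manifolds is Wall realization. That passage is missing for smooth 4-manifolds, even for $F=1$. Stable surgery does not replace it: the topological examples over $\RP^4\cs\RP^4$ that come from $\UNil$ are all homeomorphic after a bounded number of stabilizations \cite{KhanCancel}. Our aim is a form of realization that is smooth and still tells the manifolds apart.

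\subsection{Outline of proof}

A lagrangian can always be represented by disjoint smooth surfaces of bounded genus. Their exterior behaves like the desired manifold summed with a standard piece $C$, whose intersection form is zero. Reflection closes $C$ up to an isotropic manifold (Section \ref{Sec_Models}), and Theorem \ref{Thm_Main} follows (Section \ref{Sec_Embedding}). The corollaries are proven at the end of Section \ref{Sec_VC}, by cancellation (Section \ref{Sec_Cancel}) and the use of finite covers. Section \ref{Sec_Smoothing} applies the same surfaces to the smoothing problem.

\section{Models and reflection}\label{Sec_Models}

In this section, we fix $k,g\geq1$, describe the exterior of $k$ standard surfaces of genus $g$ (Lemma \ref{Lem_Model}), and construct $A_{k,g}$ (Proposition \ref{Prop_Reflection}).

\begin{defn}
Let $\Sigma$ be the closed oriented surface of genus $g$. Choose standard curves $a_1,b_1,\ldots,a_g,b_g$, parallel copies $a_j',b_j'$, and a point $z$ on none of them. In $\Sigma\x S^1=\partial(\Sigma\x D^2)$ consider the disjoint curves
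\[
a_j\x\{1\},\qquad b_j\x\{-1\},\qquad \{z\}\x S^1
\]
with their product framings, and the corresponding surfaces
\[
b_j'\x S^1,\qquad a_j'\x S^1,\qquad \Sigma\x\{\sqrt{-1}\}.
\]
Let $N$ be the boundary connected sum of $k$ copies of $\Sigma\x D^2$, and write
\[
Y:=\partial N\quad\text{and}\quad r:=k(2g+1).
\]
Then $Y$ contains framed curves $\ell_1,\ldots,\ell_r$ and closed surfaces $F_1,\ldots,F_r$. The curve $\ell_s$ meets $F_s$ once, positively for a suitable orientation, and misses the other $F_t$.
\end{defn}

\begin{lem}\label{Lem_Model}
Attaching 2-handles to $N$ along the $\ell_s$ gives $(k(S^2\x S^2))^\circ$, with the $i$-th copy of $\Sigma$ homologous to the $i$-th sphere $S^2\x\pt$. The manifold
\[
C:=k(S^2\x S^2)\setminus\Int N
\]
is homotopy equivalent to a wedge of 2-spheres. The $F_s$ form a basis of $H_2(C)$, and the intersection form of $C$ is zero.
\end{lem}

\begin{pf}
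\end{pf}
\begin{proof}
Write $D^2=[-1,1]\x I$. Attaching 3-dimensional 2-handles to $\Sigma\x[-1,1]$ along the $a_j\x\{1\}$ and $b_j\x\{-1\}$ gives $S^2\x[-1,1]$, in which $\{z\}\x[-1,1]$ is a product arc. Multiply by $I$. The first $2g$ handles thus turn $\Sigma\x D^2$ into $S^2\x D^2$. The last is attached along $\pt\x S^1$ with the product framing, which gives $(S^2\x S^2)^\circ$.

So $C$ is built on $Y$ from $r$ 2-handles and a 4-handle. Upside down, it is a 4-ball with $r$ 2-handles. The cores of the handles attached along the $\ell_s$ form a basis of $H_2(C,Y)$, and the $F_s$ are the dual basis of $H_2(C)$. Any two surfaces in $Y$ become disjoint when pushed to different depths in a collar. Hence the form is zero.
\end{proof}

\begin{prop}\label{Prop_Reflection}
The manifold $C$ embeds smoothly in a smooth isotropic 4-manifold $A_{k,g}$ that has an orientation-reversing diffeomorphism and a one-ended fundamental group.
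\end{prop}

\begin{proof}
Triangulate $C$ so that $Y$ is a flag complex. Let $\mathcal W$ be the right-angled Coxeter group with one generator for each vertex of $Y$, in which adjacent vertices commute. For a vertex $v$, let $Y_v$ be its closed star in the barycentric subdivision of $Y$. Form $\mathcal U$ from $\mathcal W\x C$ by identifying $(\gamma,y)$ with $(\gamma v,y)$ for all $y\in Y_v$.

By \cite{Davis}, $\mathcal U$ is a PL manifold on which $\mathcal W$ acts properly and cocompactly. Moreover, if the copies of $C$ are listed in order of word length, then each meets the union of its predecessors in a 3-ball in its boundary. So $\mathcal U$ is an increasing union of boundary connected sums of copies of $\pm C$. By Lemma \ref{Lem_Model}, it is simply connected, its intersection form is zero, and $H_3(\mathcal U)=0$.

The commutator subgroup $\Gamma$ of $\mathcal W$ is infinite, torsion-free, of finite index, and orientation-preserving. Put $A_{k,g}:=\mathcal U/\Gamma$. This closed manifold is isotropic. It contains the interior of a copy of $C$, and hence a copy of $C$. A generator of $\mathcal W$ reverses its orientation. The PL and smooth categories agree in dimension four, so all of this may be taken smooth. Finally, $H^1(\Gamma;\Z[\Gamma])=H^1_c(\mathcal U)=H_3(\mathcal U)=0$, so $\Gamma$ has one end.
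\end{proof}

\section{Embedding of lagrangians}\label{Sec_Embedding}

In this section, we represent a lagrangian first by surfaces (Lemma \ref{Lem_Surfaces}) and then, after adding $A_{k,g}$, by embedded spheres (Theorem \ref{Thm_Embed}). The main theorem follows.

\begin{defn}
A \textbf{dual system} of rank $k$ in a smooth 4-manifold consists of based, framed, immersed spheres $R_1,R_1^*,\ldots,R_k,R_k^*$ such that
\[
\mu(R_i)=0,\qquad\lambda(R_i,R_j)=0,\qquad\lambda(R_i,R_j^*)=\delta_{ij}.
\]
Its \textbf{double points} are those of the union of all $2k$ spheres.
\end{defn}

\begin{thm}\label{Thm_Embed}
Let $M$ be a closed smooth 4-manifold containing a dual system of rank $k$ with at most $2g$ double points. Write $M_r:=M\cs r(S^2\x S^2)$, and let $u_s,v_s$ be the two standard spheres of the $s$-th new summand. Then, for certain classes $c_s\in\{0,\pm R_1,\ldots,\pm R_k\}$, the list
\[
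R_1,\ldots,R_k,\quad v_1-c_1,\ldots,v_r-c_r
\]
is standardly embedded in $M_r\cs A_{k,g}$.
\end{thm}

Note that surgery on this list also removes the $r$ auxiliary copies of $S^2\x S^2$. We prepare for the proof with two lemmas.

\begin{lem}[Norman]\label{Lem_Norman}
Let $B_1,\ldots,B_r$ be framed immersed discs or spheres in a smooth 4-manifold. Let $v_1,\ldots,v_r$ be disjoint framed embedded spheres such that $B_s$ meets $v_t$ in exactly $\delta_{st}$ points. Then the $B_s$ can be made disjoint and embedded, keeping their boundaries, framings, and intersections with the $v_t$. Their classes change by $\Z[\pi_1]$-linear combinations of the $v_t$. If the $B_s$ are spheres on which $\lambda$ and $\mu$ vanish, then their classes need not change.
\end{lem}

\begin{proof}
Order the two sheets at each double point. If the second lies on $B_t$, tube the first along an arc in $B_t$ to a parallel copy of $v_t$. Use disjoint arcs and distinct copies. This removes the double point and subtracts $\epsilon\gamma v_t$ from the class of the first sheet, where $\epsilon$ and $\gamma$ are the sign and group element of the point. If $\lambda$ and $\mu$ vanish, then the sheets can be ordered so that these terms cancel in pairs.
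\end{proof}

\begin{lem}\label{Lem_Surfaces}
Let $M$ be a smooth 4-manifold without boundary, possibly noncompact, containing a dual system of rank $k$ with at most $2g$ double points. There is a smooth embedding $N\subset M$, trivial on $\pi_1$, in which the $i$-th copy of $\Sigma$ represents $R_i\in\pi_2(M)$. Its exterior $E:=M\setminus\Int N$ has these properties.
\begin{enumerate}
\item The map $\pi_1(E)\to\pi_1(M)$ is an isomorphism.
\item Each $\ell_s$ bounds a framed immersed disc $D_s$ in $E$.
\item The classes $F_s\in\pi_2(E)$ are represented by framed immersed spheres with
\[
\mu(F_s)=0,\qquad\lambda(F_s,F_t)=0,\qquad\lambda(D_s,F_t)=\delta_{st}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Consider the double points that lie on some $R_i$. Apart from one point of each $R_i\cap R_i^*$, they fall into pairs with equal group elements and opposite signs, for a suitable ordering of the sheets with the first sheet on some $R_i$. For each pair, join the two points by an arc in the second sheet. The arcs can be chosen disjoint and missing the other double points. Tube the first sheet to itself along this arc, which removes both points.

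The spheres $R_i$ become disjoint embedded surfaces $\Sigma_i$ of genus at most $g$, and $\Sigma_i$ meets $R_j^*$ in exactly $\delta_{ij}$ points. Since the group elements agree, each tube lifts to a tube on a lift of $R_i$ to $\wt M$. Since the signs are opposite, the tube respects orientations. So $\Sigma_i$ is oriented, lifts to $\wt M$, and represents $R_i$. Its normal bundle is trivial because $\lambda(R_i,R_i)=0$. Add small trivial handles to make its genus exactly $g$, and identify $\Sigma_i$ with $\Sigma$ so that $\Sigma_i\cap R_i^*=\{z\}$.

Each curve $a_j$ or $b_j$ on $\Sigma_i$ bounds an immersed disc in $M$ that leaves $\Sigma_i$ normally. By boundary twisting, arrange that the normal direction of the curve in $\Sigma_i$ extends to a nowhere zero normal field of the disc. Remove the interior intersections of these discs with the surfaces by tubing the discs to parallel copies of the spheres $R^*$. The latter are framed, so this does not affect framings.

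The discs leave $\Sigma_i$ along sections of its normal circle bundle over the $a_j$ and $b_j$. We may assume these sections are opposite at $a_j\cap b_j$. The curves form a basis of $H_1(\Sigma_i)$, so some trivialization of the normal bundle makes the sections constantly $1$ and $-1$ respectively. Take thin tubular neighbourhoods with these trivializations, and join them along the base paths of the $R_i$, with compatible orientations. This embeds $N$. The discs just constructed and the punctured spheres $R_i^*$ prove (2). The punctured spheres also kill the meridians of the $\Sigma_i$, which proves (1).

It follows that $\pi_1(Y)\to\pi_1(E)$ is trivial. We base all discs and surfaces by paths in $Y$. Push the $F_s$ to distinct depths in a collar of $Y$. They are then disjoint and embedded with trivial normal bundles, and $F_t$ meets $D_s$ in $\delta_{st}$ points. On each $F_s$, choose disjoint curves that cut it to a planar surface. Cap them by immersed discs in $E$, framed by boundary twisting, and compress $F_s$ along the caps. The result is an immersed sphere in the same class.

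Each cap is used twice, with opposite orientations. So the new double points, including those on the discs $D_t$, occur in pairs of opposite sign. The group elements in a pair agree because $\pi_1(F_s)\to\pi_1(E)$ is trivial. This gives the equations in (3). The spheres are framed since both $\mu(F_s)$ and $\lambda(F_s,F_s)$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Embed}]
Write $\pi:=\pi_1(M)$ and $A:=A_{k,g}$. Apply Lemma \ref{Lem_Surfaces}. Form the connected sums away from $N$ and from all the discs and spheres, so that $N\subset M_r$ has exterior
\[
E_r:=E\cs r(S^2\x S^2).
\]
We apply Lemma \ref{Lem_Norman} in $E_r$ twice, independently.

First, tube $D_s$ to $u_s$. The resulting discs have the geometric duals $v_s$. We obtain disjoint framed embedded discs $D_s'$, bounded by the $\ell_s$, with
\[
D_s'\equiv D_s+u_s\pmod{v_1,\ldots,v_r}.
\]
By Lemma \ref{Lem_Model}, the union of $N$ with tubular neighbourhoods of these discs is a copy of $(k(S^2\x S^2))^\circ$. So there is a closed smooth manifold $M'$ with
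\begin{equation}\label{Eq_TwoSums}
M_r=M'\cs k(S^2\x S^2)\qquad\text{and}\qquad E_r=M'\cs C.
\end{equation}
The spheres $S^2\x\pt$ in the first decomposition represent the $R_i$. The second gives
\[
\pi_2(E_r)=\pi_2(M')\oplus\bigoplus_s\Z[\pi]\cdot F_s.
\]
The discs $D'_s$ lie in $C^\circ$ and satisfy $\lambda(D'_s,F_t)=\delta_{st}$. Therefore
\begin{equation}\label{Eq_Annihilator}
\pi_2(M')=\{x\in\pi_2(E_r)\mid\lambda(D_s',x)=0\text{ for all }s\}.
\end{equation}

Second, tube $v_s$ to the sphere $-F_s$. The resulting spheres have the geometric duals $u_s$, and $\lambda,\mu$ vanish on them. We obtain disjoint framed embedded spheres $T_s\subset E_r$ in the classes $v_s-F_s$, with $T_s$ meeting $u_t$ in $\delta_{st}$ points. A regular neighbourhood of $T_s\cup u_s$ is a copy of $(S^2\x S^2)^\circ$. The $T_t$ may well meet the discs $D'_s$, but
\[
\lambda(D_s',T_t)=\lambda(u_s,v_t)-\lambda(D_s,F_t)=0.
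\]
By \eqref{Eq_Annihilator}, the class of $T_s$ lies in $\pi_2(M')$. Its image in $\pi_2(M_r)$ is $v_s-c_s$, where $c_s$ is the image of $F_s$. The tori among the $F_s$ bound solid tori in $N$, and the remaining $F_s$ are parallel to the copies of $\Sigma$. So $c_s$ is $0$ or $\pm R_i$.

Now add $A$. By \eqref{Eq_TwoSums} and the inclusion $C\subset A$, we have
\[
M_r\cs A=(M'\cs A)\cs k(S^2\x S^2)\qquad\text{and}\qquad M'\cs A\supset M'\cs C=E_r.
\]
So the spheres $T_s$ and $u_s$ split off $r$ copies of $S^2\x S^2$ from $M'\cs A$, which we may take disjoint from the other $k$ copies. The class of $T_s$ has no component in $\pi_2(C)$. Hence its class in $M_r\cs A$ is its image under $\pi_2(M')\to\pi_2(M_r)\to\pi_2(M_r\cs A)$, namely $v_s-c_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Main}(1)]
After surgeries below the middle dimension, we may assume that $f$ is 2-connected. After further trivial surgeries, its kernel has a preferred hyperbolic basis $e_1,f_1,\ldots,e_k,f_k$ with $k\geq1$. The framed immersions representing this basis form a dual system. Choose $g$ so that it has at most $2g$ double points, and put $A:=A_{k,g}$.

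Another $r$ trivial surgeries change $f\cs\id_A$ into a normal map $M_r\cs A\to X\cs A$. Its kernel is the hyperbolic form over $\Z[\pi*\pi_1A]$ with preferred basis $e_i,f_i,v_s,u_s$. The list in Theorem \ref{Thm_Embed} differs from the list $e_i,v_s$ by an elementary matrix, so it is a preferred basis of a lagrangian. Now apply Tool (3a) of Section \ref{Subsec_Tools}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Main}(2)]
Put $M:=X\cs k(S^2\x S^2)$, with standard spheres $e_i,f_i$. Represent each of $\alpha(e_i)$ and $\alpha(f_i)$ by taking one parallel copy of a standard sphere for every term $\pm\gamma e_j$ or $\pm\gamma f_j$, and tubing these copies together along disjoint arcs in the appropriate homotopy classes. The resulting spheres are framed. They form a dual system, because $\alpha$ preserves $\lambda$ and $\mu$. We have used $\|\alpha\|$ copies in all. Any two of them meet at most once, and the tubes create no intersections. So there are at most $\|\alpha\|^2\leq 2g$ double points.

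Apply Theorem \ref{Thm_Embed}. In $X\cs A\cs(k+r)(S^2\x S^2)$, the image under $\alpha\oplus1$ of the standard lagrangian basis is standardly embedded, up to an elementary change of basis. Such a change does not affect the class in $L_5^s$. So Tools (3a) and (3b) give the required bordism and simple homotopy equivalence. The last $k+r$ surgeries remove a connected summand, hence
\[
M_\theta\cs(k+r)(S^2\x S^2)\cong X\cs A\cs(k+r)(S^2\x S^2).\qedhere
\]
\end{proof}

\section{Cancellation of isotropic summands}\label{Sec_Cancel}

Here we show that an isotropic summand can be removed from an $h$-cobordism that respects the free product (Theorem \ref{Thm_Cancel}), and explain how to arrange that condition (Lemma \ref{Lem_Slide}). The argument cuts along a hypersurface as in \cite{CappellSplit} and caps it off as in \cite{Wall64}.

\begin{thm}\label{Thm_Cancel}
For $i=0,1$, let $X_i$ be a closed 4-manifold and $A_i$ an isotropic 4-manifold. Assume that $\ks(A_0)=\ks(A_1)$, or that the universal cover of $X_0$ is spin. Suppose $W$ is an $h$-cobordism between $X_0\cs A_0$ and $X_1\cs A_1$ that, for some base path, identifies $\pi_1X_0$ with $\pi_1X_1$ and $\pi_1A_0$ with $\pi_1A_1$. Then $X_0\sim X_1$.
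\end{thm}

\begin{proof}
Write $\pi_1W=G*\Gamma$, with $G=\pi_1X_i$ and $\Gamma=\pi_1A_i$. Let $S_i$ be the 3-sphere defining the $i$-th connected sum. Join $BG$ to $B\Gamma$ by an interval to form an aspherical complex. Each $X_i\cs A_i$ maps to this complex with $S_i$ as the preimage of the midpoint. By hypothesis, the two maps extend over $W$.

Make the extension transverse to the midpoint, with preimage $U$. It is an isomorphism on $\pi_1$ and $\dim W=5$. So the usual exchanges of 1- and 2-handles in the interior of $W$ make $U$ connected and simply connected \cite[Chapter I]{CappellSplit}. Thus
\[
W=W_X\cup_UW_A,\qquad\partial U=S_0\sqcup S_1,\qquad\pi_1W_X=G,\qquad\pi_1W_A=\Gamma.
\]
Let $\overline U$ be $U$ with two balls attached, and put $H:=H_2(\overline U)$. The homology of $(U,S_i)$ is $H$, concentrated in degree two.

Use coefficients in $\Z[G]$ through the retraction $G*\Gamma\to G$. Since $W$ is an $h$-cobordism, the Mayer--Vietoris sequence gives an isomorphism
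\begin{equation}\label{Eq_MV}
\Z[G]\otimes H_*(U,S_i)\xrightarrow{\ \cong\ }H_*(W_X,X_i^\circ;\Z[G])\oplus\bigl(\Z[G]\otimes H_*(W_A,A_i^\circ)\bigr).
\end{equation}
So both terms on the right are concentrated in degree two, and $H\to H_2(W_A,A_i^\circ)$ is a surjection onto a torsion-free group. Its kernel $\Lambda_i$ is a direct summand of $H$, and
\begin{equation}\label{Eq_Lambda}
\Z[G]\otimes\Lambda_i\xrightarrow{\ \cong\ }H_2(W_X,X_i^\circ;\Z[G]).
\end{equation}

We claim that the intersection form of $\overline U$ vanishes on $\Lambda_i$. Let $x,y\in\Lambda_i$. They are homologous in $W_A$ to classes $x',y'\in H_2(A_i^\circ)$. Since $U$ is simply connected, $x$ and $y$ map to zero in $H_2(\Gamma)$, and so do $x'$ and $y'$. By Hopf's theorem, $x'$ and $y'$ are spherical. Since $A_i$ is isotropic, $x'\cdot y'=0$. The classes $x-x'$ and $y-y'$ in $H_2(\partial W_A)$ die in the orientable manifold $W_A$, so their intersection number is zero. The mixed terms vanish because the supports are disjoint. Hence $x\cdot y=0$.

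Next, $\rk\Lambda_i=\chi(W_X)-\chi(X_i^\circ)$ by \eqref{Eq_Lambda}. Since $W_X$ has odd dimension,
\[
2\chi(W_X)=\chi(\partial W_X)=\chi(X_0^\circ)+\chi(X_1^\circ)+\rk H.
\]
So $\rk\Lambda_0+\rk\Lambda_1=\rk H$. By the claim, neither rank exceeds $\frac12\rk H$. Therefore $\Lambda_0$ is a lagrangian of $H$.

Extend a basis $x_j$ of $\Lambda_0$ by elements $y_j$ with $x_j\cdot y_{j'}=\delta_{jj'}$. After adding elements of $\Lambda_0$ to the $y_j$, they are mutually orthogonal and have squares $0$ or $1$. This is the form of $\partial B$, where $B$ is a boundary connected sum of $D^3$-bundles over $S^2$ and the $x_j$ are the fibre spheres.

If $\ks(A_0)=\ks(A_1)$, then $\ks(\overline U)=0$, because $A_0\cs\overline U\cs A_1$ bounds $W_A$. Suppose instead that $\wt X_0$ is spin. So is $\wt A_0$, whose intersection form is zero. Then $\wt W$ is spin, and $H$ is even because $U$ lifts to $\wt W$. In both cases Freedman's classification gives a homeomorphism $\overline U\cong\partial B$ under which $H_2(B)=H/\Lambda_0$.

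Put $W':=W_X\cup_UB$. The two balls of $\partial B\setminus U$ fill in $X_0^\circ$ and $X_1^\circ$. So $W'$ is a cobordism from $X_0$ to $X_1$, and both inclusions are isomorphisms on $\pi_1$. The Mayer--Vietoris map for $(W',X_0)$ is the isomorphism \eqref{Eq_MV} with $i=0$. Hence $H_*(W',X_0;\Z[G])=0$, and $H_*(W',X_1;\Z[G])=0$ by duality. Thus $W'$ is an $h$-cobordism.
\end{proof}

\begin{lem}\label{Lem_Slide}
Let $Z=Z_1\cs\cdots\cs Z_m$ be a connected sum of closed 4-manifolds whose fundamental groups $G_j$ are nontrivial, freely indecomposable, and not infinite cyclic. Then every decomposition of $\pi_1Z$ into freely indecomposable factors is induced by a decomposition of $Z$ as a connected sum of $Z_1,\ldots,Z_m$, for some choice of local orientations.
\end{lem}

\begin{proof}
By Kurosh's theorem, some automorphism of $\pi_1Z$ carries the $G_j$ to the given factors. By \cite{FR}, it is a composite of automorphisms of the factors, permutations of isomorphic factors, and partial conjugations. A partial conjugation conjugates one $G_j$ by an element $\gamma$ of another factor and fixes the remaining factors. Generators of the first two kinds preserve the collection $\{G_j\}$ and normalize the set of partial conjugations. So partial conjugations alone carry $\{G_j\}$ to the given collection.

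Each partial conjugation is induced by the homeomorphism that slides the summand $Z_j$ along a loop representing $\gamma$. If the loop reverses orientation, then the source of this homeomorphism is the connected sum formed with the opposite local orientation of $Z_j$. The composite of these homeomorphisms gives the required decomposition.
\end{proof}

\section{Manifolds with virtually cyclic fundamental group}\label{Sec_VC}

This section proves Corollaries \ref{Cor_UNil} and \ref{Cor_Orientable}. Throughout, $X$ is one of two quotients of $S^3\x\R$, with fundamental group $G$. Either $X=S^1\x L$ and $G=\langle t\rangle\x\Z/p$ with $p\geq 2$, or $X=\RP^4\cs\RP^4$ and $G=D_\infty$ is generated by
\[
t(x,y)=(x,y+1)\qquad\text{and}\qquad\rho(x,y)=(-x,-y).
\]
For $\theta\in L_5^s(\Z[G],w)$, let $X_\theta\to X$ be a simple homotopy equivalence obtained from the identity by topological Wall realization. For $n\geq1$, the \textbf{Verschiebung} $V_n:G\to G$ sends $t$ to $t^n$ and fixes $\Z/p$ or $\rho$. It is injective and preserves $w$. Our use of it, together with transfers, follows Farrell \cite{FarrellNil,FarrellUNil} and Connolly--Davis \cite{CD}.

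The first lemma produces the smooth families.

\begin{lem}\label{Lem_Family}
Let $\theta\in L_5^s(\Z[G],w)$. There is one $A=A_{k,g}$ such that, for every $n\geq1$, the manifold $X_{V_n\theta}\cs A$ is $h$-cobordant to a closed smooth manifold that is simple homotopy equivalent and stably diffeomorphic to $X\cs A$.
\end{lem}

\begin{proof}
Let $\alpha$ represent $\theta$. The matrix $V_n\alpha$ represents $V_n\theta$, has the same size as $\alpha$, and satisfies $\|V_n\alpha\|=\|\alpha\|$. So Theorem \ref{Thm_Main}(2) gives smooth manifolds $M_{V_n\theta}$ with $A$ independent of $n$. The surgeries that produce $X_{V_n\theta}$ can be performed away from a ball. They give a topological normal bordism from $X\cs A$ to $X_{V_n\theta}\cs A$ with the same obstruction as the smooth one. The union of the two bordisms along $X\cs A$ has zero obstruction. Five-dimensional surgery turns it into an $s$-cobordism.
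\end{proof}

The next lemma is a standard count (compare \cite{BDK,KPR}). Let $J\subseteq L_5^h(\Z[G],w)$ be the group of surgery obstructions of topological normal maps to $X\x I$ relative to the boundary.

\begin{lem}\label{Lem_Count}
The group $J$ is finitely generated, of rank at most one. The elements $\theta$ for which $X_\theta$ lies in a given $h$-cobordism class have finite image in $L_5^h(\Z[G],w)/J$.
\end{lem}

\begin{proof}
The group of normal invariants of $X\x I$ relative to the boundary is finitely generated, and its rank is $\dim H^3(X;\Q)\leq1$. By the surgery exact sequence, distinct cosets of $J$ give homotopy equivalences to $X$ that are not $h$-cobordant over $X$. If two such equivalences have $h$-cobordant sources, then they differ by a self-equivalence of $X$. So it suffices to show that $X$ has finitely many self-equivalences up to homotopy.

The groups $\mathrm{Out}(G)$ and $\mathrm{Aut}(\pi_3X)=\{\pm1\}$ are finite, so consider maps inducing the identity on $\pi_1$ and $\pi_3$. Since $\pi_2X=0$, the first difference class between such a map and the identity lies in $H^3(X;\pi_3X)$. It vanishes on the universal cover, so it comes from $H^3(G;\pi_3X)$. That group is finite, as $G$ is virtually cyclic. The only further difference class lies in $H^4(X;\pi_4S^3)=\Z/2$.
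\end{proof}

In the next two lemmas $X=\RP^4\cs\RP^4$. A closed manifold $Z\simeq X$ is \textbf{split} if $Z\sim P\cs P'$ for some closed manifolds $P,P'\simeq\RP^4$. A closed 4-manifold with $\pi_1=\Z/2$ and $\pi_2=0$ is homotopy equivalent to $\RP^4$, and there are two such manifolds up to homeomorphism \cite[Chapter 12]{Hillman}. So only finitely many $h$-cobordism classes are split.

For odd $n$, the subgroups of index $n$ in $D_\infty$ are all conjugate to $V_n(D_\infty)$. So $Z$ has a unique connected $n$-fold cover $Z^{(n)}$. It is again homotopy equivalent to $X$, since rescaling $\R$ identifies $X$ with $X^{(n)}$ and induces $V_n$. If $Z$ is split, then so is $Z^{(n)}$, because $(P\cs P')^{(n)}$ is the sum of $P$, $P'$, and homotopy spheres.

\begin{lem}\label{Lem_Covers}
Let $n$ range over odd positive integers.
\begin{enumerate}
\item For each closed manifold $Z\simeq X$, the cover $Z^{(n)}$ is split for all large $n$.
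\item If $\theta\in L_5(\Z[D_\infty],w)$ has finite order, then $(X_{V_n\theta})^{(n)}\sim X_\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
For Part (1), the orientation cover of $Z$ is homeomorphic to $S^1\x S^3$. So $\wt Z\cong S^3\x\R$. Let $S:=S^3\x\{0\}$. Only finitely many deck transformations fail to move $S$ off itself. For large $n$, the subgroup of index $n$ generated by $t^n$ and $t^{(n+1)/2}\rho$ contains none of them except the identity. Then $S$ embeds in $Z^{(n)}$ with a bicollar. It separates, since $D_\infty$ does not map onto $\Z$. Neither side is simply connected, since $S$ bounds no compact submanifold of $\wt Z$. So $Z^{(n)}$ is the sum of two manifolds with $\pi_1=\Z/2$ and $\pi_2=0$.

For Part (2), the $n$-fold cover of a normal bordism with obstruction $V_n\theta$ has as its obstruction the transfer of $V_n\theta$ to $G_n:=V_n(D_\infty)$. We compute this by the double coset formula (compare \cite[\S3]{Khan}). The group $G_n$ acts on $D_\infty/G_n=\Z/n$ through $\pm1$. There is one fixed point, and every other point has stabilizer $\langle t^n\rangle$. So, identifying $G_n$ with $D_\infty$ by $V_n$, the transfer is $\theta$ plus the values on $\theta$ of homomorphisms that factor through
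\[
L_5(\Z[\langle t^n\rangle])\cong L_4(\Z)\cong\Z.
\]
These values vanish because $\theta$ has finite order. Hence the cover and $X_\theta$ are ends of normal bordisms from $\id_X$ with the same obstruction, and are $h$-cobordant.
\end{proof}

\begin{lem}\label{Lem_Nonsplit}
Let $Z\simeq X$ be a closed manifold, $A=A_{k,g}$, and $n\geq1$. If $Z\cs nA$ is $h$-cobordant to a connected sum of $n+2$ non-simply connected manifolds, then $Z$ is split.
\end{lem}

\begin{proof}
The group $\pi_1(Z\cs nA)$ is the free product of two copies of $\Z/2$ and $n$ one-ended groups. By uniqueness of this decomposition, these are the fundamental groups of the $n+2$ summands. By Lemma \ref{Lem_Slide}, we may write the other end of the $h$-cobordism as $(P\cs P')\cs A'$, so that $\pi_1P\cong\pi_1P'\cong\Z/2$ and the $h$-cobordism identifies
\[
\pi_1(P\cs P')=\pi_1Z\qquad\text{and}\qquad\pi_1A'=\pi_1(nA).
\]
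Then $A'$ is orientable. The equivariant intersection form of a connected sum is the orthogonal sum of the forms induced from the summands. So $nA$ is isotropic and the form of $Z\cs nA$ vanishes. By homotopy invariance, $A'$ is isotropic too. The universal cover of $Z$ is spin. So Theorem \ref{Thm_Cancel} gives $Z\sim P\cs P'$. In particular $\pi_2P=\pi_2P'=0$, and $Z$ is split.
\end{proof}

We can now deduce the two corollaries.

\begin{proof}[Proof of Corollary \ref{Cor_UNil}]
By Theorem \ref{Thm_CD}, the group $\UNil_5(\Z;\Z^-,\Z^-)$ is infinite and torsion, so it has infinite image modulo the finitely generated group $J$. By Lemma \ref{Lem_Count}, it contains an element $\theta$ with $X_\theta$ not split. Let $A$ be given by Lemma \ref{Lem_Family}. Using Lemma \ref{Lem_Covers}(1), choose odd integers $n_1<n_2<\cdots$ inductively so that, with $Z_j:=X_{V_{n_j}\theta}$,
\[
Z_i^{(n_j)}\text{ is split whenever }i<j.
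\]
On the other hand, $Z_j^{(n_j)}\sim X_\theta$ is not split, by Lemma \ref{Lem_Covers}(2). Let $M_j\sim Z_j\cs A$ be the smooth manifold of Lemma \ref{Lem_Family}. It satisfies (1).

Since $Z_j^{(n_j)}$ is not split, neither is $Z_j$. So Lemma \ref{Lem_Nonsplit} with $n=1$ gives (3).

Finally, suppose $M_i\sim M_j$ with $i<j$, and put $n:=n_j$. Then $Z_i\cs A\sim Z_j\cs A$. By Kurosh's theorem, the normal closure of $\pi_1A$ is characteristic in $D_\infty*\pi_1A$. So the $h$-cobordism respects the quotient $D_\infty$. Its cover corresponding to a subgroup of index $n$ in that quotient shows
\[
Z_i^{(n)}\cs nA\ \sim\ Z_j^{(n)}\cs nA.
\]
Since $Z_i^{(n)}$ is split, the left side is $h$-cobordant to a sum of $n+2$ non-simply connected manifolds. By Lemma \ref{Lem_Nonsplit}, $Z_j^{(n)}$ is split. This contradiction proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Orientable}]
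Let $X=S^1\x L$. The group $L_4^h(\Z[\Z/p])$ has rank at least two \cite[\S13A]{Wall}, and product with $S^1$ embeds it in $L_5^s(\Z[G])$ \cite{Shaneson}. By Lemma \ref{Lem_Count}, some product $\theta=S^1\x\eta$ has infinite order in $L_5^h(\Z[G])/J$. A map $S^1\to S^1$ of degree $n$ is oriented bordant to $n$ copies of the identity, so $V_n\theta=n\theta$. By Lemma \ref{Lem_Count} again, the manifolds $X_{n\theta}$ lie in infinitely many $h$-cobordism classes.

Let $A$ be given by Lemma \ref{Lem_Family}. The groups $G$ and $\pi_1A$ are freely indecomposable, not infinite cyclic, and not isomorphic. So, by Lemma \ref{Lem_Slide} and Theorem \ref{Thm_Cancel}, the relation $X_{m\theta}\cs A\sim X_{n\theta}\cs A$ implies $X_{m\theta}\sim X_{n\theta}$. Hence the smooth manifolds of Lemma \ref{Lem_Family} also lie in infinitely many $h$-cobordism classes.
\end{proof}

\section{On smoothing topological 4-manifolds}\label{Sec_Smoothing}

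A closed 4-manifold with $\ks=0$ becomes smoothable after adding copies of $S^2\x S^2$ \cite[\S8.6]{FQ}. Here too an isotropic summand can be used instead.

\begin{thm}
Let $Z$ be a closed topological 4-manifold with $\ks(Z)=0$ and arbitrary fundamental group. Then $Z\cs A_{k,g}$ is smoothable for some $k$ and $g$.
\end{thm}

We use the simply connected case of the disc embedding theorem \cite[Theorem 5.1A]{FQ}, \cite{PRT}. Suppose that immersed discs $D_s$ in a simply connected 4-manifold are bounded by a link in its boundary. Suppose also that there are framed immersed spheres $F_s$ satisfying the equations of Lemma \ref{Lem_Surfaces}(3). Then there are disjoint flat topologically embedded discs with the same framed boundaries.

\begin{proof}
Choose $k\geq1$ and a smooth structure on $M:=Z\cs k(S^2\x S^2)$. Let $O\subset M$ be the interior of $(k(S^2\x S^2))^\circ$, with the induced smooth structure. It is simply connected. Represent a hyperbolic basis of $H_2(O)$ by smoothly immersed spheres, and add local kinks to make them framed. They form a dual system. For large $g$, Lemma \ref{Lem_Surfaces} gives a smooth embedding $N\subset O$, and the disc embedding theorem applies in $O\setminus\Int N$.

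By Lemma \ref{Lem_Model}, the union of $N$ with the resulting topological 2-handles is a copy of $(k(S^2\x S^2))^\circ$ inside $O$. Its complement in $O$ is simply connected and has $H_2=0$. So that complement is a twice-punctured homotopy 4-sphere, and this homotopy sphere is $S^4$ by Freedman's classification. Therefore the smooth manifold $M\setminus\Int N$ is homeomorphic to $Z\cs C$, by a homeomorphism that is the identity on $Y$. It follows that the smooth manifold
\[
(M\setminus\Int N)\cup_Y(A_{k,g}\setminus\Int C)
\]
is homeomorphic to $Z\cs A_{k,g}$.
\end{proof}

\end{document}
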